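\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\D}{\mathfrak{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cha}{\mathrm{Ch}^{\ge 0}}
\newcommand{\ccn}{\mathrm{CAlg}^{\ge 0}}
\newcommand{\dgi}{\mathrm{DGR}_I^*}
\newcommand{\cosi}{\mathrm{Rings}_I^\Delta}
\newcommand{\weq}{\overset{\sim}{\longrightarrow}}
\DeclareMathOperator{\ho}{Ho}
\DeclareMathOperator{\map}{Map}
\DeclareMathOperator{\tot}{Tot}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator*{\colim}{colim}

\theoremstyle{plain}
\newtheorem{them}{Theorem}[section]
\newtheorem{coro}[them]{Corollary}
\newtheorem{lemm}[them]{Lemma}
\newtheorem{propo}[them]{Proposition}
\theoremstyle{definition}
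\newtheorem{defi}[them]{Definition}
\newtheorem{rema}[them]{Remark}
\newtheorem{nota}[them]{Notation}
\newtheorem{opers}[them]{Power operations}
\newtheorem{killing}[them]{Killing a class}

\begin{document}

\title[Cosimplicial versus $E_\infty$-rings]{Cosimplicial versus $E_\infty$-rings: a commutative Dold-Kan correspondence and a Nullstellensatz}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In characteristic zero, a connected $E_\infty$-algebra (one with $H^{<0}=0$ and $H^0=k$) has an augmentation, which is unique up to homotopy. We show that in characteristic $p$ it may have no map to any field, and we find what replaces the ground field. For $k$ algebraically closed we construct an explicit connected algebra $W_k$ such that
\[
\pi_0\map_k(E,W_k)=*\qquad\text{for every connected }E.
\]
The cohomology of $W_k$ is the ring which Benson and Etingof conjectured to be that of the higher Verlinde category $\mathrm{Ver}_{p^\infty}$. We also prove a commutative Dold-Kan correspondence over $\Z$: $E_\infty$-rings without negative cohomology are modelled by strictly commutative cosimplicial rings, and by strictly commutative cochain $DG$-rings, indexed by finite sets and injections. From the two results we deduce a Nullstellensatz. Every nonzero $E_\infty$-ring without negative cohomology maps to some $W_k$, and the $W_k$ are exactly the algebraically closed objects among such rings.
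\end{abstract}

\maketitle

\section{Introduction}

Normalization identifies cosimplicial abelian groups with cochain complexes in nonnegative degrees; write $K$ for its inverse. Castiglioni and Corti\~nas \cite{cc} proved that this correspondence survives the addition of an associative product, in the sense that $K$ induces an equivalence
\begin{equation}
\ho DGR^*\weq\ho\mathrm{Rings}^\Delta .
\end{equation}
For a commutative product there are three theories to compare: commutative cochain $DG$-rings, cosimplicial commutative rings, and those $E_\infty$-rings which are \emph{coconnective}, that is, have no negative cohomology. Over $\Q$ they agree, and they describe the functions on To\"en's affine stacks (see \cite{fr}, \cite{to}, \cite{dag}, \cite{mm}). This geometric picture depends on the existence of points. Call an $E_\infty$-algebra over a field $k$ \emph{connected} if it is coconnective and $H^0=k$. In characteristic zero every connected algebra has a map to $k$, unique up to homotopy (\cite{dag}, \S4). In characteristic $p$ the three theories differ, and we shall see that a connected algebra need not map to any field. The purpose of this paper is to determine the points of arbitrary coconnective $E_\infty$-rings, and to prove a Dold-Kan correspondence for them.

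Let $k$ be algebraically closed of characteristic $p$. The Hopf algebra $k[t^{1/p^\infty}]/(t)$, in which the $t^{1/p^i}$ are primitive, defines a group scheme $\alpha$. The cochains of $\alpha$ form a cosimplicial commutative ring, with a weight grading coming from the exponent of $t$. We invert the cohomology generator $x_0$ of highest weight, and keep the part of weight zero:
\begin{equation}\label{introw}
W_k:=\big(C^*(\alpha,k)[x_0^{-1}]\big)_0 .
\end{equation}
In characteristic zero we put $W_k=k$. Our main result (Theorem \ref{terminal}) is that $W_k$ is a terminal object of the homotopy category of connected algebras:
\begin{equation}\label{introterm}
\pi_0\map_k(E,W_k)=*\qquad(E\text{ connected}).
\end{equation}
No finiteness condition is imposed on $E$. The reason why $k$ is too small is that an $E_\infty$-algebra has Steenrod operations of negative degree, and these can send a class of positive degree to $1$. We show that $W_k$ contains exactly one class for each possible list of values of these operations (\ref{cofree}), and that there are no higher obstructions (\ref{free}).

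For the Dold-Kan correspondence we use rings indexed by the category $I$ of finite sets and injections. We define categories $\dgi$ and $\cosi$ of strictly commutative cochain $DG$ and cosimplicial $I$-rings, and prove (Theorem \ref{dk}) that after inverting quasi-isomorphisms both become the $\infty$-category of coconnective $E_\infty$-rings:
\begin{equation}\label{introdk}
\dgi[\mathrm{qis}^{-1}]\underset{K}{\weq}\cosi[\mathrm{qis}^{-1}]\underset{\tot}{\weq}\ccn .
\end{equation}
The use of $I$ to make $E_\infty$-algebras strictly commutative is due to Richter and Shipley \cite{rsh}, and Richter and Sagave \cite{rsa} gave such a model for the cochains of a space. What \eqref{introdk} adds is that every coconnective $E_\infty$-ring has a model without terms of negative degree, and a resolution by discrete objects. We obtain these by the method of coconnectively flat maps of \cite{dag} and \cite{mm}.

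A discrete object can be divided by an ideal. This allows us to pass from any coconnective ring to a connected algebra over a field (\ref{field}). Together with \eqref{introterm} it shows that every nonzero coconnective $E_\infty$-ring has a point
\begin{equation}
E\longrightarrow W_k ,
\end{equation}
and that the $W_k$ are precisely the Nullstellensatzian objects of $\ccn$ (Theorem \ref{null}). This notion is due to Burklund, Schlank and Yuan \cite{bsy}, who classified such objects at each finite chromatic height. Among all $E_\infty$-algebras over $\Fp$, with $p$ odd, Riedel \cite{rie} found that their $\pi_0$ is neither reduced nor noetherian. Burklund and Subramanian \cite{bs} treated perfect $\Fp$-algebras, which form a subcategory of $\ccn$; there one only gets the algebraically closed fields. As another application of \eqref{introterm}, we show that a fiber functor on the heart of a tensor $t$-structure extends uniquely to the whole stable category, once scalars are extended to $W_k$ (\ref{fiber}).

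The ring $H^*W_k$ has appeared before. It is the algebra $\mathcal{E}_\infty(p)$ of Benson and Etingof \cite{be}, conjectured by them to be $\mathrm{Ext}^*(\one,\one)$ in the category $\mathrm{Ver}_{p^\infty}$. A conjecture of Benson, Etingof and Ostrik \cite{beo} predicts that every symmetric tensor category of moderate growth maps to $\mathrm{Ver}_{p^\infty}$. We neither use nor prove these conjectures. However \eqref{introterm} is an analogue of the second one for $E_\infty$-algebras, and it characterizes the ring in the first one by a universal property.

Section \ref{notation} fixes notation and introduces $I$-rings. The functor $K$ is studied in Section \ref{compa}, and flat descent in Section \ref{covers}. The equivalences \eqref{introdk} and the reduction to fields are proved in Section \ref{doldkan}. We construct $W_k$ in Section \ref{algw} and compute the free connected algebras in Section \ref{secfree}. Section \ref{secnull} contains the proof of \eqref{introterm} and its consequences.

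\section{Coconnective rings and $I$-rings}\label{notation}

Complexes are graded cohomologically. A complex is \emph{connective} if $H^{>0}=0$, and \emph{discrete} if it is connective and coconnective. We use the language of \cite{htt} and \cite{ha}. An \emph{algebra} is a commutative algebra object of a symmetric monoidal $\infty$-category, and tensor products, limits and colimits of algebras are derived. We write $\ccn$ for the $\infty$-category of coconnective algebras in $D(\Z)$. If $S$ is a connective and $E$ a coconnective algebra, then
\begin{equation}\label{trunc}
\map(S,E)\simeq\hom(H^0S,H^0E).
\end{equation}
In particular $E$ is naturally an algebra over the ring $H^0E$.

Let $I$ be the category of finite sets and injections, and write $m$ for $\{1,\dots,m\}$. Put $\D_I=\mathrm{Fun}(I,D(\Z))$, with the objectwise $t$-structure and the convolution product induced by disjoint union. The shifts of the objects $M_m=\Z[\hom_I(m,-)]$ generate $\D_I$ under colimits. We have $M_0=\one$, $M_m\otimes M_n=M_{m+n}$, and
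\begin{equation}\label{conv}
(M_m\otimes X)(U)=\bigoplus_{f:m\hookrightarrow U}X(U\setminus f(m)).
\end{equation}
The same formula holds for the underived convolution. If $m\ge1$, the symmetric group $\Sigma_r$ permutes the summands of $(M_m^{\otimes r}\otimes X)(U)$ freely.

\begin{defi}
An \emph{$I$-$DG$-ring} is a functor $A:I\to\cha$ with $A(\emptyset)=\Z$, equipped with natural products $A(U)\otimes A(V)\to A(U\sqcup V)$ which are strictly unital, associative and graded commutative. An \emph{$I$-ring} is one concentrated in degree $0$. An algebra $X$ in $\D_I$ is \emph{reduced} if $X(\emptyset)=\Z$. Thus $I$-rings are the same as discrete reduced algebras. An object of $\D_I$ is \emph{locally constant} if it sends every injection between nonempty sets to an equivalence. We write $\dgi$ for the category of locally constant $I$-$DG$-rings, and $\cosi$ for that of cosimplicial $I$-rings whose totalization is locally constant. A map in either category is a \emph{quasi-isomorphism} if it induces one of total complexes at every $U\in I$.
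\end{defi}

\begin{lemm}\label{plus}
There is an equivalence $E\mapsto E^+$ between $\ccn$ and the $\infty$-category of reduced, locally constant, coconnective algebras in $\D_I$, such that $E^+(U)=E$ for $U\neq\emptyset$.
\end{lemm}
\begin{proof}
The functor $\colim_I$ is symmetric monoidal, and is left adjoint to the constant diagram functor. The inclusion of reduced algebras has the right adjoint $X\mapsto X\times_{X(\emptyset)}\Z$, where $X(\emptyset)$ and $\Z$ are extended by zero to nonempty sets. Let $E\mapsto E^+$ be the composite of the two right adjoints.

The subcategory $I_+$ of nonempty sets is contractible, because of the natural maps $U\to U\sqcup 1\leftarrow 1$. Hence it is cofinal in $I$. It follows that $X(U)\to\colim_IX$ is an equivalence if $X$ is locally constant and $U\ne\emptyset$. So the unit and counit are equivalences on the objects in question.
\end{proof}

\section{Comparison between $DG$ and cosimplicial $I$-rings}\label{compa}

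Let $\Lambda_n$ be the exterior $DG$-ring on generators $e_0,\dots,e_n$ of degree $-1$, with $de_i=1$. It is a contractible complex, and is cosimplicial in $[n]$. For $A\in\cha$ put
\begin{equation}
K^nA=Z^0(A\otimes\Lambda_n).
\end{equation}
This is the Dold-Kan functor, with the product considered in \cite{cc}. Indeed, the exterior algebra on the cocycles $e_j-e_0$ is $\Lambda\Z^n$, and $a\otimes x\mapsto(-1)^{i(i-1)/2}d(e_0ax)$ identifies $\bigoplus_iA^i\otimes\Lambda^i\Z^n$ with $K^nA$. Since $\Lambda_n$ is graded commutative, $K$ carries $\dgi$ to $\cosi$.

\begin{propo}\label{kequi}
The functor $K:\dgi\to\cosi$ induces an equivalence between the $\infty$-categories obtained by inverting quasi-isomorphisms.
\end{propo}
\begin{proof}
Let $\mathfrak{M}$ be the category of cosimplicial $I$-$DG$-rings with locally constant totalization. It contains $\dgi$ and $\cosi$. We show that each inclusion has an inverse up to natural quasi-isomorphisms.

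For $X\in\mathfrak{M}$, let $\tilde X^n$ be the part of $X^n\otimes\Lambda_n$ in degrees $\ge0$, and let $\kappa(X)^n$ consist of its $0$-cocycles. There are natural multiplicative maps
\[
\kappa(X)\longrightarrow\tilde X\longleftarrow X .
\]
The first is a quasi-isomorphism for each $n$, because $X^n\otimes\Lambda_n$ is acyclic. The cokernel of the second is $\bigoplus_{j\ge1}X^{\bullet,t+j}\otimes\Lambda^j(\Z^{\bullet+1})$ in $DG$-degree $t\ge0$. The cosimplicial group $\Z^{\bullet+1}$ is contractible, and functors applied codimensionwise preserve cosimplicial homotopies. So the cokernel has acyclic total complex. Moreover $\kappa$ is the identity on $\cosi$. Thus it is an inverse of the inclusion $\cosi\subset\mathfrak{M}$.

Give $\cha$ the model structure whose fibrations are the surjections and whose weak equivalences are the quasi-isomorphisms (see \cite{cc}, \S4). Its trivial cofibrations are generated by the maps $0\to D$, where $D$ is $\Z\overset{1}{\to}\Z$ in two consecutive degrees. If $A$ is an $I$-$DG$-ring and $m\ge1$, the strict convolution of $A$ with the strict symmetric algebra on $M_m\otimes D$ is, at each $U$, the sum of $A(U)$ and of contractible complexes $A(V)\otimes D^{\otimes r}$. This follows from \eqref{conv}. Therefore the model structure transfers along $A\mapsto(A(m))_{m\ge1}$ to a combinatorial one on all $I$-$DG$-rings.

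Let $X\to X'$ be a functorial fibrant replacement for the injective model structure on cosimplicial objects, and put $TX=\lim_\Delta X'$. Evaluation at $m\geq1$ is a right Quillen functor to unbounded complexes, where homotopy limits over $\Delta$ are total complexes. Hence
\[
TX\longrightarrow X'\longleftarrow X
\]
are quasi-isomorphisms, and so is $A\to TA$ for $A\in\dgi$. Thus $T$ is an inverse of the inclusion $\dgi\subset\mathfrak{M}$. Finally, $K$ is the restriction of $\kappa$ to $\dgi$.
\end{proof}

\section{Flat descent}\label{covers}

In this section algebras are taken in $\D_I$, or in $D(k)$ for a field $k$. The following notion is the coconnective faithful flatness of \cite{mm}; compare \cite{dag}, \S4.1.

\begin{defi}
A map $E\to E'$ of coconnective algebras is a \emph{cover} if $(E'/E)\otimes_EN$ is coconnective for every coconnective $E$-module $N$.
\end{defi}

For such $N$ the module $E'\otimes_EN$ is then coconnective, and $H^0N$ injects into its $H^0$. In particular $E'\otimes_E-$ detects the vanishing of bounded below modules. Covers are stable under transfinite composition, and under pushout along any map of coconnective algebras.

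\begin{lemm}\label{aug}
Let $F\to\one$ be an augmented algebra with augmentation ideal $F_+$. If $F_+[1]\otimes-$ preserves coconnective objects, then $F\to\one$ is a cover.
\end{lemm}
\begin{proof}
We have $\one/F=F_+[1]$. The bar construction gives $F_+[1]\otimes_FN$ an exhaustive increasing filtration with quotients $F_+[1]^{\otimes j}\otimes N$, $j\ge1$.
\end{proof}

\begin{lemm}\label{descent}
Let $E$ be coconnective and let $C$ be a cosimplicial $E$-algebra. If all the latching maps $L^nC\to C^n$ are covers, where $L^0C=E$, then $E\simeq\tot C$.
\end{lemm}
\begin{proof}
Assume first that $C$ is the \v{C}ech conerve of a cover $E\to E'$. For a cosimplicial coconnective module, the fiber of $\tot\to\tot_n$ lies in degrees $>n$. Hence $E'\otimes_E-$ commutes with such totalizations. It turns $E\to C$ into a split augmented cosimplicial object. So it annihilates the cone of $E\to\tot C$, which must then vanish.

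In general, for a finite simplicial set $Y$, let $C(Y)$ be the colimit of the $E$-algebras $C^n$ over the simplices of $Y$. Induction on cells shows that these are coconnective and that inclusions induce covers. Choose a small full subcategory of coconnective $E$-algebras which contains them and is closed under pushouts of covers. The covers define a Grothendieck topology on its opposite, for which $C$ is a hypercover of $E$. By the first case, $E'\mapsto\map(M_m[-q],E')$ is a sheaf; in $D(k)$ replace $M_m$ by $k$. This sheaf is $q$-truncated, so it satisfies descent for hypercovers (\cite{htt}, 6.5.2.9 and \S6.5.3).
\end{proof}

\section{Dold-Kan equivalence for commutative rings}\label{doldkan}

\begin{lemm}\label{factor}
Let $X\to B$ be a map from a reduced coconnective algebra in $\D_I$ to an $I$-ring. Then it factors as $X\to B'\to B$, where $B'$ is an $I$-ring and $X\to B'$ is a cover.
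\end{lemm}
\begin{proof}
Let $y\in H^q(X(m))$ with $m,q\ge1$. It defines a map to $X$ from the free algebra $F$ on $M_m[-q]$. We have
\[
F_+\otimes N=\bigoplus_{r\ge1}\big((M_m[-q])^{\otimes r}\otimes N\big)_{h\Sigma_r}.
\]
By \eqref{conv}, each value of this functor is a sum of complexes $N(V)[-qr]$. So $F\to\one$ is a cover, by \ref{aug}. Its pushout $X\to X\otimes_F\one$ is a cover by a reduced algebra, and kills $y$. The map to $B$ extends over the pushout, since $H^q(B(m))=0$. Kill all the classes $y$ in succession, and repeat the whole process countably many times. The colimit $B'$ is discrete.
\end{proof}

\begin{them}\label{dk}
The functors $K$ and $\tot$ induce equivalences of $\infty$-categories
\[
\dgi[\mathrm{qis}^{-1}]\weq\cosi[\mathrm{qis}^{-1}]\weq\ccn .
\]
\end{them}
\begin{proof}
By \ref{kequi} we only have to consider $\tot$, whose target we identify with $\ccn$ by \ref{plus}. We use the approximation theorem (\cite{cis}, 7.6.15), in the following form. Let $\Phi$ be a functor from a category of fibrant objects to an $\infty$-category with finite limits. Assume that it preserves the terminal object and pullbacks along fibrations, and inverts exactly the weak equivalences. Assume also that every map $E\to\Phi(B)$ is equivalent over $\Phi(B)$ to the image of a map $C\to B$. Then $\Phi$ exhibits its target as the localization of its source.

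The category $\cosi$ is a category of fibrant objects. Its fibrations are the surjections, and a path object of $B$ is given by $B(U)^{\Delta[1]}$ for $U\ne\emptyset$ (see \cite{cc}, \S4). All the assumptions but the last are clear.

A map $E^+\to\tot B$ makes $B$ a cosimplicial $E^+$-algebra. We build a map $C\to B$ of cosimplicial $E^+$-algebras by induction, so that each $C^n$ is an $I$-ring and each latching map of $C$ is a cover. Suppose this has been done in codimensions $<n$. By \cite{htt}, A.2.9.14--16, applied to $\Delta\times[1]$, to continue is to factor the map
\begin{equation}\label{reedy}
L^nC\longrightarrow M^nC\times_{M^nB}B^n ,
\end{equation}
where $M^n$ is the matching object. The source is obtained from $E^+$ by finitely many pushouts of earlier latching maps, so it is reduced and coconnective. By the Dold-Kan decomposition, $M^nC$ is a finite sum of retracts of the $C^j$ with $j<n$, and $B^n\to M^nB$ has a section in $\D_I$. So the target is discrete. It is also reduced: for $n=0$ it is $B^0$, and for $n>0$ the matching categories have a terminal object. Thus \ref{factor} applies to \eqref{reedy} and provides $C^n$.

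Since $I$-rings form an ordinary category, $C\to B$ is a strict map of cosimplicial $I$-rings. By \ref{descent}, $E^+\simeq\tot C$ over $\tot B$.
\end{proof}

The algebra $E\otimes_{H^0E}H^0E/\mathfrak p$ is seldom coconnective. Discrete covers give another way of dividing by $\mathfrak p$.

\begin{propo}\label{field}
Let $E\in\ccn$ and let $\mathfrak p$ be a minimal prime of $H^0E$. There is a map $E\to E'$ in $\ccn$ such that $H^0E'$ is an algebraically closed field and $H^0E\to H^0E'$ has kernel $\mathfrak p$.
\end{propo}
\begin{proof}
Let $\mathcal N\subset\D_I$ consist of the $X$ with $\colim_nX(n)=0$, the colimit being taken along the standard inclusions. By \eqref{conv} it is a localizing tensor ideal. So the localization $L$ with kernel $\mathcal N$ preserves algebras (\cite{ha}, 2.2.1.9). Put $\Psi(X)=(LX)(\emptyset)$. If $X$ is coconnective then $\tau^{<0}LX\in\mathcal N$, so $\tau^{<0}LX\to LX$ is null, and $\Psi(X)$ is coconnective. If $X$ is an algebra and $\Psi(X)=0$, then the unit of $LX$ is null, and $X\in\mathcal N$.

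After localizing $E$ at $\mathfrak p$, we may assume that $\mathfrak p$ is maximal and consists of nilpotent elements. Apply \ref{factor} to the map from $E^+$ to the terminal $I$-ring. We get a cover $E^+\to B$, and so $H^0E\subset B(U)$ for $U\neq\emptyset$. Let $J\subset B$ be the ideal generated by $\mathfrak p\subset B(1)$. We claim that the unit $1_U\in B(U)$ never lies in $J(U)$. Otherwise $1_U=\sum a_jb_j$ with $a_j\in\mathfrak p\subset B(\{u_j\})$ and $b_j\in B(U\setminus\{u_j\})$. For $N$ large, every product of $N$ of the $a_j$ is zero. The $N$-th power of the equation then says that $1=0$ in $B(U\sqcup\dots\sqcup U)$, which is absurd.

Thus $\Psi(B/J)$ is a nonzero object of $\ccn$. As $L$ inverts the map from $E^+$ to the constant diagram $E$, we obtain maps
\[
E\longrightarrow\Psi(E^+)\longrightarrow\Psi(B/J).
\]
The composite kills each $a\in\mathfrak p$. Indeed, $L$ also inverts the inclusion of the subfunctor $\one_+\subset\one$ which is zero at $\emptyset$ and $\Z$ elsewhere, and the map $\one_+\to(H^0E)^+\to B/J$ given by $a$ is zero.

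Now localize $\Psi(B/J)$ at a minimal prime and iterate. The colimit is nonzero and coconnective, and each element of its $H^0$ is zero or invertible. To finish, extend scalars to an algebraic closure of this field.
\end{proof}

\section{The algebra $W$}\label{algw}

From now on $k$ is an algebraically closed field. In this section it has characteristic $p>0$. Put $d=2$ if $p$ is odd. If $p=2$, put $d=1$, read $Sq^s$ for $P^s$, and take all the exponents $\epsilon$ below to be $0$.

\begin{opers}\label{ops}
We recall some facts from \cite{may}, \cite{bmms}, Chapter IX, and \cite{man}, \S5. The cohomology of an $E_\infty$-algebra over $k$ has natural operations
\[
\beta^\epsilon P^s:H^q\to H^{q+d(p-1)s+\epsilon}\qquad(s\in\Z,\ \epsilon\in\{0,1\}).
\]
They are additive and Frobenius semilinear, vanish when $ds+\epsilon>q$, and satisfy the Cartan formulas. Only $P^0$ acts nontrivially on $1$. For $\sigma=(s_1,\epsilon_1,\dots,s_l,\epsilon_l)$ put
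\[
\theta_\sigma=\beta^{\epsilon_l}P^{-s_l}\cdots\beta^{\epsilon_1}P^{-s_1},
\]
and let $\sigma'$ be $\sigma$ without its last pair. Call $\sigma$ \emph{admissible} if $s_{j+1}\le ps_j-\epsilon_j$ for $j<l$. Consider the free algebra $\sym(k[-m])$ on a class $x$ of degree $m$. Its cohomology is free graded commutative (polynomial if $p=2$) on the generators
\begin{equation}\label{gens}
x,\qquad\theta_\sigma x\quad(\sigma\text{ admissible},\ ds_l+|\theta_{\sigma'}x|>0).
\end{equation}
Let $m\ge1$. If $\theta_\sigma x$ has degree $0$, the inequality in \eqref{gens} says that $s_l\ge1$. So the generators of degree $0$ are indexed by the finite set
\[
\A_m=\Big\{\sigma\text{ admissible}:\ s_j\ge1\text{ for all }j,\ \sum_j\big(d(p-1)s_j-\epsilon_j\big)=m\Big\}.
\]
For a connected algebra $A$ they define a natural additive map
\begin{equation}\label{chi}
\chi:H^mA\to k^{\A_m},\qquad\chi(y)=(\theta_\sigma y)_\sigma .
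\end{equation}
\end{opers}

Let $\alpha=\spec k[t^{1/p^\infty}]/(t)$ be as in the introduction, and give $t$ the weight $2/d$. The totalization $C$ of the cosimplicial commutative ring $\mathcal O(\alpha)^{\otimes\bullet}$ is an $E_\infty$-algebra graded by $\Z[1/p]$. Since $\alpha$ is an inverse limit of Frobenius kernels of $\mathbb G_a$, the cohomology of $C$ and its operations are known (\cite{sfb}, \S1). We have
\[
H^*C=k[x_0,x_1,\dots]\otimes\Lambda(\lambda_1,\lambda_2,\dots),
\]
where $|x_i|=d$, $|\lambda_i|=1$, both have weight $p^{-i}$, and the $\lambda_i$ are omitted if $p=2$. The only nonzero operations on the generators are
\begin{equation}\label{opsgen}
\begin{gathered}
P^1x_i=x_i^p\quad(i\ge0),\qquad P^0x_i=x_{i-1}\quad(i\ge1),\\
\beta P^0\lambda_i=\pm x_{i-1}\quad(i\ge1),\qquad P^0\lambda_i=\lambda_{i-1}\quad(i\ge2).
\end{gathered}
\end{equation}
Inverting the homogeneous class $x_0$ gives another graded $E_\infty$-algebra. We define $W=W_k$ as its part of weight zero. A basis of $H^*W$ consists of the monomials
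\begin{equation}\label{mono}
w=x_0^{-a}\prod_{i\ge1}\lambda_i^{\epsilon_i}x_i^{b_i},\qquad a=\sum_{i\ge1}(\epsilon_i+b_i)p^{-i}\in\Z .
\end{equation}
The degree of $w$ is $\sum\epsilon_i(1-2p^{-i})+\sum db_i(1-p^{-i})$, which is positive unless $w=1$. Thus $W$ is connected. Setting $x_0=1$ identifies $H^*W$ with the algebra $\mathcal E_\infty(p)$ of \cite{be}, \S3.

The next computation resembles Miller's description of the Brown-Gitler modules by means of a polynomial ring \cite{mil}.

\begin{propo}\label{cofree}
The map $\chi:H^mW\to k^{\A_m}$ is bijective for every $m\ge1$.
\end{propo}
\begin{proof}
By the Cartan formulas, the only nonzero operation on $x_0^{-a}$ is $P^{-a}x_0^{-a}=x_0^{-pa}$. For $w$ as in \eqref{mono} put
\[
w'=x_0^{-pa+\epsilon_1+b_1}\prod_{i\ge2}\lambda_{i-1}^{\epsilon_i}x_{i-1}^{b_i}.
\]
Note that $a$, $\epsilon_1$ and $w'$ determine $w$. From \eqref{opsgen} we get $\beta^\epsilon P^sw=0$ for $s<-a$, and
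\[
P^{-a}w=w'\quad(\epsilon_1=0),\qquad\qquad P^{-a}w=0,\quad\beta P^{-a}w=\pm w'\quad(\epsilon_1=1).
\]
Let $0\ne y\in H^mW$, and let $a\geq1$ be the largest exponent that occurs in its monomials. If one of the monomials with this exponent has $\epsilon_1=0$, then $P^{-a}y\ne0$. Otherwise $\beta P^{-a}y\ne0$. In both cases the degree has dropped. By induction, some composite of operations sends $y$ to a nonzero scalar.

The value of this composite on the universal class $x$ is a polynomial in the generators \eqref{gens}. It has cohomological degree $0$ and no constant term, so each of its monomials contains a generator of degree $\le0$. Those of negative degree vanish in $W$. Hence $\chi(y)\ne0$, and $\chi$ is injective.

Next we compare dimensions. Let $l$ be the largest index which occurs in a monomial $w\neq1$. Put $s_1=a$ and $s_{j+1}=ps_j-\epsilon_j-b_j$. These are integers, and $s_j=\sum_{i\ge j}(\epsilon_i+b_i)p^{j-1-i}$. So $s_j\ge1$ for $j\le l$, and $s_{l+1}=0$. The degree of $w$ is
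\[
-ds_1+\sum_j(\epsilon_j+db_j)=\sum_j\big(d(p-1)s_j-\epsilon_j\big).
\]
The conditions $b_j\ge0$ amount to admissibility. This gives a bijection between the monomials of degree $m$ and $\A_m$. By semilinearity, $\chi$ is therefore a homomorphism between two vector groups of the same dimension. Being injective on $k$-points, it is surjective.
\end{proof}

\begin{rema}\label{nopoint}
The class $\xi=x_1^p/x_0\in H^{d(p-1)}W$ satisfies $P^{-1}\xi=1$. Hence $W$ has no map to a nonzero discrete ring. A cosimplicial commutative ring, or a commutative cochain $DG$-ring, maps to its term of degree zero. So $W$ has no model of either kind, and the category $I$ cannot be removed from Theorem \ref{dk}.
\end{rema}

\section{Free connected algebras}\label{secfree}

\begin{nota}
If $k$ has characteristic zero we put $W=k$ and $\A_m=\emptyset$, and the only generator in \eqref{gens} is $x$. Then \ref{cofree} is trivially true. A \emph{weighted algebra} is an $E_\infty$-algebra $X=\bigoplus_{r\ge0}X_r$ graded by the natural numbers, with $X_0=k$. It has a canonical augmentation.
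\end{nota}

The following proposition says that a class with $\chi(y)=0$ has no secondary invariants in degree zero.

\begin{propo}\label{free}
For each $m\ge1$ there are a connected weighted algebra $F_m$ and a class $x\in H^mF_m$ such that, for every connected algebra $A$, evaluation at $x$ is a bijection
\[
\pi_0\map_k(F_m,A)\longrightarrow\ker(\chi:H^mA\to k^{\A_m}).
\]
\end{propo}
\begin{proof}
Let $F=\sym(k[-m])$, with $x$ in weight $1$. Write $H^*F=H_-\otimes H_+$, where $H_-$ is generated by the classes \eqref{gens} of degree $\le0$ and $H_+$ by the others. It suffices to find a map $S\to F$ of weighted algebras which identifies $H^*S$ with $H_-$. Indeed, $F_m:=F\otimes_Sk$ then has cohomology $H_+$, so it is connected. Moreover $\map_k(S,A)$ is the discrete set $k^{\A_m}$, by \eqref{trunc}. So $\map_k(F_m,A)$ is the union of those components of $\map_k(F,A)$ on which $\chi$ vanishes.

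Call a weighted algebra \emph{positive} if its augmentation ideal has cohomology only in degrees $\ge1$. The space of weighted maps from a connective weighted algebra to a positive one is contractible. Hence every weighted algebra $X$ has a universal map to a positive one, $\bar X$. It is obtained by replacing $X$ with $X\otimes_{\sym(\tau^{\le0}X_r)}k$ for $r=1,2,\dots$ in turn. If $X$ is already positive in weights $<r$, this leaves those weights unchanged and gives $\bar X_r=\tau^{\ge1}X_r$. Tensor products of positive algebras are positive, so $X\mapsto\bar X$ preserves tensor products.

The diagonal of $k[-m]$ makes $F$ a cogroup. Therefore $F\to\bar F$ is a map of cogroups, and we may form the cobar construction
\[
S:=\tot\big(F\otimes\bar F^{\otimes\bullet}\big)\longrightarrow F
\]
in weighted algebras. The generators \eqref{gens} are primitive, since the operations are additive. Those of degree $\le0$ vanish in $\bar F$, so we get a map of Hopf algebras $\phi:H_+\to H^*\bar F$. We prove by induction on $r$ that in weights $\le r$ the map $\phi$ is bijective and $H^*S=H_-$.

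The second assertion follows from the first. In weights $\le r$ the cosimplicial vector space $H^*(F\otimes\bar F^{\otimes\bullet})$ is then the cobar complex of the cofree $H_+$-comodule $H_-\otimes H_+$, whose cohomotopy is $H_-$ in codimension $0$. There is no problem of convergence, because the normalized complex has finite length in each weight.

Assume both assertions in weights $<r$. Let $S'=\tau^{\le0}S$ be the connective cover, and put $F'=F\otimes_{S'}k$. As $S'$ is connective, $\bar F\simeq\bar{F'}$. Consider the spectral sequence
\[
\Tor^{H^*S'}(H^*F,k)\Longrightarrow H^*F' .
\]
In weights $\le r$, the normalized bar complex for the left hand side agrees with that for $\Tor^{H_-}(H^*F,k)=H_+$, except that $H^*S'_r$ replaces $(H_-)_r$. Both of these lie in internal degrees $\le0$. So in weights $<r$, and in the positive internal degrees of weight $r$, the left hand side is $H_+$, concentrated in $\Tor_0$. A class of $\Tor_i$ of internal degree $t$ has total degree $t-i$, and the differentials lower $t$. Hence $F'$ has cohomology $H_+$ in weights $<r$, and $H^{\ge1}F'_r=(H_+)_r$. By the construction of $\bar{F'}$, the map $\phi$ is bijective in weight $r$.
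\end{proof}

\section{The Nullstellensatz}\label{secnull}

We need a lemma on homogeneous spaces; its proof follows standard lines. Recall that an affine group scheme is \emph{unipotent} if each nonzero representation has a nonzero fixed vector.

\begin{lemm}\label{unip}
Let $G$ be a unipotent affine group scheme over $k$, acting on an ordinary commutative $k$-algebra $R$ with $R^G=k$. Then:

\noindent{\rm i)} Every equivariant $R$-module is flat.

\noindent{\rm ii)} Every $k$-point of a $G$-stable subalgebra extends to $R$. In particular $R$ has a $k$-point.

\noindent{\rm iii)} The group $G(k)$ acts transitively on the $k$-points of $R$.
\end{lemm}
\begin{proof}
A nonzero stable ideal contains a nonzero invariant, so it is $R$. The Fitting ideals of a finitely generated equivariant module are stable, because they commute with base change. So each is $0$ or $R$, and the module is locally free (\cite{stacks}, Tag 07ZD). Any equivariant module is a filtered union of finitely generated ones. This proves i).

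By Zorn's lemma, for ii) it is enough to extend a point from a stable subalgebra $R_1$ to a stable subalgebra $R_2$ which is finitely generated over it. By i), applied to $R_1$, the module $R_2/R_1$ is flat. So the finitely generated $k$-algebra $R_2\otimes_{R_1}k$ is nonzero, and has a $k$-point.

The orbit of a point gives an equivariant map $R\to\mathcal O(G)$. Its kernel is a proper stable ideal, hence zero. Now iii) follows from ii) applied to $\mathcal O(G)$.
\end{proof}

\begin{killing}\label{kill}
Let $A$ be connected, $m\ge1$, and let $y\in H^mA$ satisfy $\chi(y)=0$. By \ref{free}, $y$ defines a map $F_m\to A$. Put
\[
A'=A\otimes_{F_m}k,\qquad\Gamma=k\otimes_{F_m}k,\qquad R=H^0A' .
\]
By \ref{aug}, $A\to A'$ is a cover and $\Gamma$ is coconnective. The \v{C}ech conerve of $F_m\to k$ makes $\Gamma$ a cogroup. That of $A\to A'$ is $A'\otimes\Gamma^{\otimes\bullet}$, and gives a coaction
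\begin{equation}\label{coact}
A'\longrightarrow A'\otimes\Gamma
\end{equation}
which is a map of $A$-algebras. The Hopf algebra $H^0\Gamma$ is graded by weight, with $k$ in weight zero, so $G=\spec H^0\Gamma$ is unipotent. It acts on the graded ring $H^*A'$ through the projection $H^*\Gamma\to H^0\Gamma$. By \ref{descent}, $R^G=H^0A=k$. Thus by \ref{unip}, $H^*A'$ is flat over $R$ and we may choose a point $\rho:R\to k$. Then
\[
A'':=A'\otimes_{R}k
\]
is a connected $A$-algebra in which $y$ vanishes.
\end{killing}

\begin{them}\label{terminal}
Let $k$ be an algebraically closed field.

\noindent{\rm i)} Every map $W\to A$ of connected algebras has a retraction, and any two retractions are homotopic.

\noindent{\rm ii)} For every connected algebra $E$, the space $\map_k(E,W)$ is nonempty and connected.
\end{them}
\begin{proof}
Maps $E\to W$ correspond to retractions of $W\to E\otimes W$. So each half of i) implies the corresponding half of ii).

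Apply \ref{kill} successively to the images of all the classes of $A$ which lie in the kernel of $\chi$, taking colimits at limit ordinals. Repeat the whole process countably many times. The result is a connected algebra $A_\infty$ on which $\chi$ is injective in every positive degree. The composite
\[
H^mW\longrightarrow H^mA_\infty\overset{\chi}{\longrightarrow}k^{\A_m}
\]
is bijective, by \ref{cofree}. Hence $u:W\to A_\infty$ is an equivalence, and $A\to A_\infty\simeq W$ is a retraction. This proves existence.

For uniqueness, we show that in the situation of \ref{kill} every map $g:A\to W$ extends to $A''$. Since $\chi(gy)=\chi(y)=0$, we have $gy=0$. By \ref{free}, the composite $F_m\to W$ is homotopic to the one which factors through the augmentation. So $g$ extends to a map $g':A'\to W$. Let $\rho'$ be the point it induces on $R$. By \ref{unip} iii), some $\gamma\in G(k)$ carries $\rho'$ to $\rho$.

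The case $A=k$ of \ref{kill} shows that $\Gamma\otimes_{H^0\Gamma}k$, formed by means of $\gamma$, is connected. By the existence statement, there is thus a map $\tilde\gamma:\Gamma\to W$ which induces $\gamma$ on $H^0$. Compose \eqref{coact} with $(g',\tilde\gamma):A'\otimes\Gamma\to W$. We obtain another extension of $g$, and it induces $\rho$ on $R$. By \eqref{trunc} it factors through $A''$, as we wanted.

By transfinite induction, any retraction $A\to W$ now extends to a map $h:A_\infty\to W$ with $hu\simeq1$. Then $h\simeq u^{-1}$, which determines the retraction up to homotopy.
\end{proof}

Following \cite{bsy}, we call a nonzero $E\in\ccn$ \emph{Nullstellensatzian} if every nonzero compact object of the $\infty$-category of coconnective $E$-algebras has an $E$-algebra map to $E$. For ordinary commutative rings, the analogous condition singles out the algebraically closed fields.

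\begin{them}\label{null}
{\rm i)} Let $E\in\ccn$ and let $\mathfrak p$ be a minimal prime of $H^0E$. There are an algebraically closed field $k$ and a map $E\to W_k$ whose kernel on $H^0$ is $\mathfrak p$. In particular every nonzero coconnective $E_\infty$-ring maps to some $W_k$.

\noindent{\rm ii)} An object of $\ccn$ is Nullstellensatzian if and only if it is equivalent to $W_k$ for some algebraically closed field $k$.
\end{them}
\begin{proof}
Part i) follows from \ref{field} and \ref{terminal} ii).

Let $A$ be a nonzero compact coconnective $W_k$-algebra. By \ref{field} it maps to a connected algebra over an algebraically closed field $k'\supset k$. The latter is an algebra over $W_k\otimes_kk'=W_{k'}$. So \ref{terminal} i) gives a map of $W_k$-algebras $A\to W_k\otimes_kk'$. By compactness it factors through $W_k\otimes_kR$ for a finitely generated subalgebra $R\subset k'$. Composing with a $k$-point of $R$, we see that $W_k$ is Nullstellensatzian.

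Conversely, let $E$ be Nullstellensatzian, and choose a map $E\to W_{k'}$. Coconnective $E$-algebras form a reflective subcategory of all $E$-algebras which is closed under filtered colimits, so it is compactly generated. Thus $W_{k'}$ is a filtered colimit of compact ones, and each of them retracts onto $E$. It follows that $H^*E\to H^*W_{k'}$ is injective. It also follows that a finite system of equations over $H^*E$, built from ring operations and power operations, has a solution in $H^*E$ if it has one in $H^*W_{k'}$. Hence $k=H^0E$ is an algebraically closed field and, by \ref{cofree}, $\chi:H^mE\to k^{\A_m}$ is bijective for all $m\geq1$. The map $E\to W_k$ of \ref{terminal} commutes with $\chi$, and is therefore an equivalence.
\end{proof}

\begin{coro}\label{fiber}
Let $\mathfrak C$ be a small stable symmetric monoidal $\infty$-category with exact tensor product. Let $\mathfrak A$ be the heart of a bounded $t$-structure on $\mathfrak C$. Assume that $\mathfrak A$ is a rigid monoidal subcategory and that $\mathrm{End}(\one)=k$ is algebraically closed. If $\omega$ is an exact $k$-linear symmetric monoidal functor from $\mathfrak A$ to vector spaces, then $W\otimes\omega$ extends to an exact symmetric monoidal functor $\mathfrak C\to\Mod_W$. The extension is unique up to equivalence.
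\end{coro}
\begin{proof}
Exact functors on $D^b(\mathfrak A)$ are the same as functors on $\mathfrak A$ which take short exact sequences to cofiber sequences (\cite{bckw}, \S7.4). This also holds for symmetric monoidal functors, since the acyclic complexes form a tensor ideal. We thus get symmetric monoidal functors
\[
\Ind\mathfrak C\overset{f}{\longleftarrow}\Ind D^b(\mathfrak A)\overset{\omega}{\longrightarrow}D(k),
\]
and $\omega$ is $t$-exact. The objects of $\mathfrak A$ are compact dualizable generators of the source and of the target of $f$. So its right adjoint $r$ is conservative, preserves colimits and satisfies the projection formula. By \cite{mnn}, 5.29, $\Ind\mathfrak C$ is then the $\infty$-category of modules over the algebra $A=r(\one)$. Therefore the extensions of $W\otimes\omega$ correspond to the algebra maps $\omega(A)\to W$.

For $Y\in\mathfrak A$ we have $\hom(Y[j],A)=\hom_{\mathfrak C}(Y[j],\one)$. This is zero for $j>0$, and is $\hom_{\mathfrak A}(Y,\one)$ for $j=0$. Hence $A$ is coconnective with $H^0A=\one$. So $\omega(A)$ is connected, and \ref{terminal} ii) applies.
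\end{proof}

\begin{thebibliography}{99}

\bibitem{be} D. Benson, P. Etingof, \emph{On cohomology in symmetric tensor categories in prime characteristic}, Homology Homotopy Appl. \textbf{24} (2022); arXiv:2008.13149.

\bibitem{beo} D. Benson, P. Etingof, V. Ostrik, \emph{New incompressible symmetric tensor categories in positive characteristic}, Duke Math. J. \textbf{172} (2023), 105--200.

\bibitem{bmms} R. Bruner, J.P. May, J. McClure, M. Steinberger, \emph{$H_\infty$ ring spectra and their applications}, Lecture Notes in Math. 1176, Springer, 1986.

\bibitem{bckw} U. Bunke, D.-C. Cisinski, D. Kasprowski, C. Winges, \emph{Controlled objects in left-exact $\infty$-categories and the Novikov conjecture}, arXiv:1911.02338.

\bibitem{bsy} R. Burklund, T. Schlank, A. Yuan, \emph{The chromatic Nullstellensatz}, arXiv:2207.09929.

\bibitem{bs} R. Burklund, V. Subramanian, \emph{Fixed points via tilting}, arXiv:2611.01985.

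\bibitem{cc} J.L. Castiglioni, G. Corti\~nas, \emph{Cosimplicial versus DG-rings: a version of the Dold-Kan correspondence}, J. Pure Appl. Algebra \textbf{191} (2004), 119--142.

\bibitem{cis} D.-C. Cisinski, \emph{Higher categories and homotopical algebra}, Cambridge Univ. Press, 2019.

\bibitem{fr} B. Fresse, \emph{Homotopy of operads and Grothendieck-Teichm\"uller groups, Part 2}, Math. Surveys Monogr. 217, Amer. Math. Soc., 2017.

\bibitem{htt} J. Lurie, \emph{Higher topos theory}, Ann. of Math. Studies 170, Princeton Univ. Press, 2009.

\bibitem{dag} J. Lurie, \emph{Derived algebraic geometry VIII: quasi-coherent sheaves and Tannaka duality theorems}, preprint, 2011.

\bibitem{ha} J. Lurie, \emph{Higher algebra}, 2017.

\bibitem{man} M. Mandell, \emph{$E_\infty$ algebras and $p$-adic homotopy theory}, Topology \textbf{40} (2001), 43--94.

\bibitem{mm} A. Mathew, S. Mondal, \emph{Affine stacks and derived rings}, preprint.

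\bibitem{mnn} A. Mathew, N. Naumann, J. Noel, \emph{Nilpotence and descent in equivariant stable homotopy theory}, Adv. Math. \textbf{305} (2017), 994--1084.

\bibitem{may} J.P. May, \emph{A general algebraic approach to Steenrod operations}, Lecture Notes in Math. 168, Springer, 1970, 153--231.

\bibitem{mil} H. Miller, \emph{The Sullivan conjecture on maps from classifying spaces}, Ann. of Math. \textbf{120} (1984), 39--87.

\bibitem{rsa} B. Richter, S. Sagave, \emph{A strictly commutative model for the cochain algebra of a space}, Compos. Math. \textbf{156} (2020), 1718--1743.

\bibitem{rsh} B. Richter, B. Shipley, \emph{An algebraic model for commutative $H\Z$-algebras}, Algebr. Geom. Topol. \textbf{17} (2017), 2013--2038.

\bibitem{rie} F. Riedel, \emph{Nilpotence phenomena over $\mathbb E_\infty$-rings in positive characteristic}, arXiv:2508.12462.

\bibitem{stacks} \emph{The Stacks project}, stacks.math.columbia.edu.

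\bibitem{sfb} A. Suslin, E. Friedlander, C. Bendel, \emph{Support varieties for infinitesimal group schemes}, J. Amer. Math. Soc. \textbf{10} (1997), 729--759.

\bibitem{to} B. To\"en, \emph{Champs affines}, Selecta Math. \textbf{12} (2006), 39--135.

\end{thebibliography}

\end{document}
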